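\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\lp}{\lambda_\perp}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\osc}{\operatorname{osc}}

\title{Random walks with drift among random traps:\\ sharp survival asymptotics for heavy-tailed steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
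We consider the annealed survival probability of a random walk among Bernoulli traps. For centered walks its decay is given by the Donsker--Varadhan theorem, and for walks with drift and bounded steps it is exponential. We treat walks with drift and heavy-tailed steps. Here the symmetric Rayleigh quotient gives the wrong order, and no exponential change of measure removes the drift. We determine the logarithm of the survival probability, with its exact constant, in every dimension. For polynomial tails with finite variance it is of order $n^{(d+1)/(d+3)}(\log n)^{2/(d+3)}$. For stretched exponential tails the exponent increases continuously from $(d+1)/(d+3)$ to $1$. The main step is an asymptotically sharp Faber--Krahn inequality for the non-self-adjoint transition operator, for which thin tubes parallel to the drift are asymptotically optimal. It is proved by an exponential conjugation adapted to the cross-sections of an arbitrary set, Fourier coercivity, and a rank-one bound for the long jumps. We also obtain the return probabilities of non-centered heavy-tailed walks on lamplighter groups.
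\end{abstract}

\tableofcontents

\section{Definitions and main results}

Let $\Gamma\subset\R^d$, $d\ge1$, be a lattice of covolume one. Let $(S_n)$ be a random walk on $\Gamma$ with $S_0=0$, whose step $X$ has law $p$. Put
\[
R_n=\#\{S_0,\dots,S_n\},\qquad Z_n=\E\,e^{-\nu R_n},\qquad \nu>0.
\]
If each site is independently a trap with probability $1-e^{-\nu}$, then $Z_n$ is the probability that the walk has met no trap by time $n$. The problem is to find the asymptotics of $\log Z_n$.

For centered walks attracted to a symmetric stable law of index $a$, Donsker and Varadhan \cite{DV75,DV79} proved that $-\log Z_n$ is asymptotic to a constant times $n^{d/(d+a)}$. The constant is given by a Faber--Krahn problem. Sznitman's enlargement of obstacles \cite{Sz}, adapted to the lattice by Antal \cite{An}, gives a second proof. The confinement of the surviving walk in a ball is studied in \cite{Bo,BC,DFSX1}. Further symmetric heavy-tailed walks, and applications to wreath products, are treated in \cite{SZ}.

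A drift changes the answer. For Brownian motion and nearest-neighbor walks the decay becomes exponential, with a transition between a confined and a ballistic phase; see \cite{GP,EL,Sz,IV,DFSX2}. These works absorb the drift by an exponential change of measure, which is unavailable when the steps have no exponential moments. To our knowledge, even the order of $\log Z_n$ has not been determined for such walks. This is the case that we settle, under regularity hypotheses on the tail.

The interaction of a drift with rare jumps against it is understood in one dimension without traps. Aurzada and Dereich \cite{AD} describe it in the small deviations of L\'evy processes. Vo \cite[Proposition~9.1]{Vo} shows that a drift on an interval, perturbed by a rank-one kernel of size $\eps$, has principal eigenvalue $T^{-1}\log(1/\eps)$ to leading order, where $T$ is the travel time. He treats more general kernels by comparison with rank-one kernels, and we use that comparison in Section~\ref{sec:long}. In the trapping problem the domain is not given, so the estimate has to hold uniformly over all sets of a prescribed volume.

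We assume throughout that $v=\E X$ exists and $v\ne0$, and that for some $a\in(1,2]$ and $\sigma>0$,
\begin{equation}\label{eq:stable}
\E\,e^{i\xi\cdot(X-v)}=1-\sigma|\xi|^a+o(|\xi|^a)\qquad(\xi\to0).
\end{equation}
As $|x|\to\infty$ in $\Gamma$, we assume one of the following.
\begin{itemize}
\item[(P)] $-\log p(x)\sim(d+\alpha)\log|x|$ for some $\alpha\ge a$. In this case we put $\gamma=0$.
\item[(S)] $-\log p(x)\sim h(|x|)$, where $h:[0,\infty)\to(0,\infty)$ is continuous, nondecreasing and regularly varying of index $\gamma\in[0,1)$, and $h(t)/\log t\to\infty$.
\end{itemize}
A walk on $\Z^d$ with finite nondegenerate covariance $\Sigma$ satisfies \eqref{eq:stable} after a linear change of variables of determinant one, with $a=2$ and $2\sigma=(\det\Sigma)^{1/d}$. This is why we allow a general lattice. When $\gamma=0$ the tail hypothesis is unaffected by such a change. When $\gamma>0$ it requires the tail to be radial, on the logarithmic scale, for the norm defined by the covariance. Examples on $\Z^d$, with $0\ne x_0\in\Z^d$, are $p(x)\propto(1+|x-x_0|)^{-d-\alpha}$ with $1<\alpha\ne2$, and $p(x)\propto e^{-|x-x_0|^\gamma}$.

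Put
\[
r=\frac{d-1}{a},\qquad c=d+\alpha-2-r>0,\qquad
H(L)=\begin{cases}c\log(2+L)&\text{under (P)},\\ h(L)&\text{under (S)},\end{cases}
\]
where $c$ is only used under (P). For $d\ge2$, let $\mu$ be the principal Dirichlet eigenvalue of $(-\Delta)^{a/2}$ on the ball of volume one in $\R^{d-1}$, and set
\[
\lp(A)=\sigma\mu A^{-1/r},\qquad \lp(0)=+\infty.
\]
For $d=1$, set $\lp(A)=0$ if $A\ge1$ and $\lp(A)=+\infty$ if $A<1$. Finally, let
\begin{equation}\label{eq:Lambda}
\Lambda(V)=\min_{L>0}\left\{\frac{|v|H(L)}{L}+\lp\Big(\frac VL\Big)\right\},\qquad
F_n=\min_{V\ge1}\{\nu V+n\Lambda(V)\}.
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:stable}, $v\neq 0$, and \textup{(P)} or \textup{(S)}. For every $\nu>0$, as $n\to\infty$,
\[
-\log Z_n\sim-\log\E\big[e^{-\nu R_n};\,S_n=0\big]\sim F_n .
\]
\end{theorem}

The three terms in \eqref{eq:Lambda} describe the following strategy. A tube parallel to $v$, of length $L$ and volume $V$, is free of traps, which costs $\nu V$. The walk runs along the tube at its natural speed and pays $\lp(V/L)$ per step to avoid the lateral boundary. After about $L/|v|$ steps it returns to the entrance in one jump, which costs $H(L)$. Under (P), that jump has about $L$ possible times and about $L^{1+r}$ possible targets. This lowers the exponent from $d+\alpha$ to $c$.

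That no other strategy is better follows from a spectral statement. For a finite set $U\subset\Gamma$, let $e^{-\lambda(U)}$ be the spectral radius of the matrix $(p(y-x))_{x,y\in U}$.

\begin{theorem}\label{thm:FK}
Under the same hypotheses,
\[
\inf_{\#U\le V}\lambda(U)\sim\Lambda(V)\qquad(V\to\infty).
\]
The infimum is asymptotically attained by circular cylinders with axis parallel to $v$.
\end{theorem}

We shall see that $\Lambda(V)=V^{-1/(q-1)+o(1)}$, where
\[
q=1+\frac1{1-\gamma}+r .
\]
The symmetric part of the operator only gives the lower bound $V^{-a/d}$, which is of smaller order. We recover the effect of the drift by conjugating with an exponential weight whose slope, at each height along $v$, is determined by the area of the section of $U$. Jensen's inequality shows that the weight varies by less than $H(t)$ over any distance $t$. This is the condition under which the long jumps remain harmless.

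In the next statement, $(\sigma\mu/r)^r$ is read as $1$ when $d=1$.

\begin{corollary}\label{cor:explicit}
\textup{(i)} Under \textup{(P)}, with $q=2+(d-1)/a$,
\[
-\log Z_n\sim q\left[\frac{\nu c|v|}{q}\Big(\frac{\sigma\mu}{r}\Big)^r\right]^{1/q}n^{1-1/q}(\log n)^{1/q}.
\]
For $a=2$ the order is $n^{(d+1)/(d+3)}(\log n)^{2/(d+3)}$.

\textup{(ii)} Under \textup{(S)} with $h(t)\sim bt^\gamma$ and $0<\gamma<1$,
\[
-\log Z_n\sim q\left[\nu\big((1-\gamma)b|v|\big)^{1/(1-\gamma)}\Big(\frac{\sigma\mu}{r}\Big)^r\right]^{1/q}n^{1-1/q},
\qquad 1-\frac1q=\frac{2+(d-1)(1-\gamma)}{2+(d+1)(1-\gamma)}.
\]
\end{corollary}

\begin{proof}
Put $k=1/(1-\gamma)$. For $B>0$, the weighted arithmetic--geometric mean inequality and its equality case give
\begin{equation}\label{eq:AMGM}
\min_{L,A>0}\big\{\nu LA+n|v|BL^{\gamma-1}+n\lp(A)\big\}
=q\left[\nu\Big(\frac{|v|B}{k}\Big)^k\Big(\frac{\sigma\mu}{r}\Big)^r\right]^{1/q}n^{1-1/q}.
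\end{equation}
In case (ii), the minimizing lengths in \eqref{eq:Lambda} and \eqref{eq:AMGM} tend to infinity, so we may take $B=b$.

In case (i), take $B=(c/q)\log n$. The minimizer in \eqref{eq:AMGM} has $L=n^{1/q+o(1)}$, so that $H(L)\sim B$. This gives the upper bound on $F_n$. At a minimizer for $F_n$ we then have $n|v|H(L)/L\le n^{1-1/q+o(1)}$. Hence $L\ge n^{1/q-o(1)}$ and $H(L)\ge(1-o(1))B$, which gives the lower bound.
\end{proof}

\begin{corollary}\label{cor:lamp}
\textup{(i)} On the lamplighter group $\Z_2\wr\Gamma$, consider the walk which at each step randomizes the current lamp, moves according to $p$, and randomizes the new lamp. Its return probability at time $n$ is $\exp(-(1+o(1))F_n)$, with $\nu=\log2$.

\textup{(ii)} In both cases of Corollary~\ref{cor:explicit}, $q\nu R_n/F_n\to1$ in probability under $Z_n^{-1}e^{-\nu R_n}\,d\PP$.
\end{corollary}

\begin{proof}
Given the path, the lamps at the visited sites are independent and uniform. The return probability is therefore $\E[2^{-R_n};S_n=0]$, and (i) follows. In (ii), Corollary~\ref{cor:explicit} shows that the logarithm of the mean of $e^{t\nu R_n}$, divided by $F_n$, tends to $1-(1-t)^{1/q}$ for $t<1$. This function has derivative $1/q$ at $0$. The exponential Chebyshev inequality concludes the proof.
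\end{proof}

We do not treat the borderline cases $a=1$ and $\gamma=1$, or anisotropic stable limits. Nor do we prove that the conditioned path is localized in a single tube.

\textbf{Plan of the paper.} Section~\ref{sec:prelim} collects the relevant scales and two analytic estimates. Section~\ref{sec:tube} bounds the eigenvalue of a tube from above. Section~\ref{sec:conj} states the matching estimate for arbitrary environments, Proposition~\ref{prop:key}, and constructs the weight. Section~\ref{sec:long} deals with the long jumps and proves Theorem~\ref{thm:FK}. Section~\ref{sec:ann} proves Theorem~\ref{thm:main}.

\section{Preliminary estimates}\label{sec:prelim}

For given $V$ we write $\Lambda=\Lambda(V)$, and $L=L(V)$ denotes a minimizer in \eqref{eq:Lambda}.

\begin{lemma}\label{lem:scales}
\textup{(i)} The function $\Lambda(V)$ is nonincreasing and $V\Lambda(V)$ is nondecreasing.

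\textup{(ii)} As $V\to\infty$, we have $L\to\infty$ and $\Lambda\asymp H(L)/L$. If $d\ge2$, then $\Lambda\asymp\lp(V/L)$. If $d=1$, then $V/2<L\le V$. Consequently
\[
L\Lambda\to\infty,\qquad \Lambda=L^{\gamma-1+o(1)},\qquad V=L^{1+r(1-\gamma)+o(1)},\qquad F_n=n^{1-1/q+o(1)},
\]
and $L\le V$ for large $V$.
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:scales}}]
The first monotonicity is clear. Replacing $(V,L)$ by $(V/t,L/t)$ gives $\Lambda(V/t)\le t\Lambda(V)$ for $t\ge1$, which is the second.

The choice $L=\sqrt V$ shows that $\Lambda\to0$. Since $H\ge H(0)>0$, the minimizer tends to infinity. Doubling $L$ multiplies the first term in \eqref{eq:Lambda} by $2^{\gamma-1}+o(1)$, and halving $L$ multiplies it by $2^{1-\gamma}+o(1)$. For $d\ge2$ the second term is multiplied by $2^{1/r}$ and $2^{-1/r}$, respectively. Minimality therefore forces the two terms to be comparable. For $d=1$, doubling would improve any $L\le V/2$. The remaining assertions follow from $H(L)=L^{\gamma+o(1)}$, $H(L)\to\infty$ and $V/L\asymp\Lambda^{-r}$.
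\end{proof}

For an integer $N\ge1$ put $\T=\Gamma/N\Gamma$ and $\widetilde\T=\R^d/N\Gamma$. For a real function $f$ on $\T$, let $\|f\|$ be its $\ell^2$ norm, and set
\[
Pf(x)=\sum_{z\in\Gamma}p(z)f(x+z),\qquad \cE(f)=\langle f,(1-P)f\rangle.
\]
Fix a basis $b_1,\dots,b_d$ of $\Gamma$ and put $\mathcal C=\sum_i[0,1)b_i$. Let $\tilde f$ be the function on $\widetilde\T$ equal to $f(x)$ on $x+\mathcal C$.

\begin{lemma}\label{lem:fourier}
The following hold with constants independent of $N$ and $f$.

\textup{(i)} $\|f(\cdot+z)-f\|\le C|z|\,\cE(f)^{1/2}$ for $z\in\Gamma$.

\textup{(ii)} For every $\eps\in(0,1)$ there is a real trigonometric polynomial $F$ on $\widetilde\T$ such that
\[
\|F\|_{L^2}\le\|f\|,\qquad (1-\eps)\sigma\|(-\Delta)^{a/4}F\|_{L^2}^2\le\cE(f),\qquad
\|F-\tilde f\|_{L^2}^2\le C_\eps\,\cE(f).
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:fourier}}]
Let $\Gamma^*=\{\xi:\xi\cdot\Gamma\subset2\pi\Z\}$. Write $f(x)=\sum_\xi f_\xi e^{i\xi\cdot x}$, choosing each frequency of minimal length in its class modulo $\Gamma^*$. With $\hat p(\xi)=\E e^{i\xi\cdot X}$,
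\[
\cE(f)=N^d\sum_\xi\big(1-\operatorname{Re}\hat p(\xi)\big)|f_\xi|^2.
\]
By \eqref{eq:stable}, there is a small $\theta>0$ such that $1-\operatorname{Re}\hat p(\xi)\ge1-|\hat p(\xi)|\ge(1-\eps)\sigma|\xi|^a$ for $|\xi|\le\theta$. Since $p>0$ outside a finite set, $\operatorname{Re}\hat p<1$ off $\Gamma^*$. Hence $N^d\sum|\xi|^2|f_\xi|^2\le C\cE(f)$, which gives (i).

For (ii), let $F$ be the sum of the terms with $|\xi|\le\theta$. The first two bounds are immediate. For $y\in\mathcal C$, Parseval's identity gives
\[
\sum_{x\in\T}|F(x+y)-f(x)|^2=N^d\sum_{|\xi|\le\theta}|e^{i\xi\cdot y}-1|^2|f_\xi|^2+N^d\sum_{|\xi|>\theta}|f_\xi|^2\le C_\eps\cE(f).
\]
Integration over $\mathcal C$ gives the third.
\end{proof}

The next lemma is a Faber--Krahn inequality with a finite penalty. We use the P\'olya--Szeg\H{o} inequality: symmetric decreasing rearrangement does not increase $\|(-\Delta)^{a/4}g\|_{L^2(\R^{d-1})}$ for $0<a\le2$; see \cite{AL}.

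\begin{lemma}\label{lem:softFK}
Let $d\ge2$, let $\Gamma'$ be a lattice in $\R^{d-1}$, and let $\eps\in(0,1)$. There are $K$ and $C$ with the following property. If $N\ge1$, $A>0$, and $E\subset\R^{d-1}/N\Gamma'$ has measure at most $A$, then every smooth real $g$ on this torus satisfies
\[
(1+\eps)\sigma\|(-\Delta)^{a/4}g\|_{L^2}^2+K\lp(A)\int_{E^c}g^2\ge\big((1-\eps)\lp(A)-CN^{-a}\big)\|g\|_{L^2}^2.
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:softFK}}]
We first prove, on $\R^{d-1}$ and for $|E|\le A$, that
\begin{equation}\label{eq:softR}
\sigma\|(-\Delta)^{a/4}g\|_{L^2}^2+K\lp(A)\int_{E^c}g^2\ge(1-\eps)\lp(A)\|g\|_{L^2}^2.
\end{equation}
By scaling and rearrangement we may assume that $A=1$ and that $E$ is a ball of volume one. Suppose that \eqref{eq:softR} fails for $K=j$ and a normalized function $g_j$, for every $j$. Then $(g_j)$ is bounded in $H^{a/2}$ and its mass outside $E$ tends to zero. A subsequence converges in $L^2$ to a normalized function which vanishes outside $E$ and has energy at most $(1-\eps)\sigma\mu$. This contradicts the definition of $\mu$.

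Now let $\chi$ be smooth and real, supported in a fundamental cell of $\Gamma'$, with $\|\chi\|_{L^2}=1$. Put $\chi_y(x)=N^{-(d-1)/2}\chi((x-y)/N)$. Apply \eqref{eq:softR} to $\chi_yg$ and to the lift of $E$ to the support of $\chi_y$. Then integrate over $y$ in a fundamental cell of $N\Gamma'$. The terms without derivatives become the corresponding integrals over the torus. In the first term, the multiplier $|\xi|^a$ becomes the mean of $|\xi+\zeta/N|^a$, where $\zeta$ has density proportional to $|\hat\chi|^2$. This mean is at most $(1+\eps)|\xi|^a+C_\eps N^{-a}$.
\end{proof}

\section{The principal eigenvalue of a tube}\label{sec:tube}

Put $e_0=v/|v|$, and let $x^\perp$ be the projection of $x$ on $e_0^\perp$. For $d\ge2$, let $B$ be the centered open ball of volume one in $e_0^\perp$, and put $w=(V/L)^{1/(d-1)}$. When $d=1$, all conditions on $x^\perp$ are omitted.

\begin{proposition}\label{prop:tube}
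Let $0<\eps<1/8$ and
\[
U=\{x\in\Gamma:\ -2\eps L\le e_0\cdot x\le(1+3\eps)L,\ x^\perp\in wB\}.
\]
For large $V$ we have $\#U\le(1+6\eps)V$ and $\lambda(U)\le(1+7\eps)\Lambda$.
\end{proposition}

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:tube}}]
For $d\ge2$, Lemma~\ref{lem:scales} gives $w^a\asymp1/\Lambda=o(L)$. Thus $w\to\infty$ and $w=o(L)$. In every dimension, counting lattice points gives the bound on $\#U$. It also shows that
\[
D=\{x\in\Gamma:\ 0\le e_0\cdot x\le\eps L,\ x^\perp\in\tfrac w2B\}
\]
has cardinality comparable to $V$.

\smallskip
\noindent\emph{Step 1: one passage through the tube.}
For $x\in D$ and $t\le L/|v|$, let $G_t$ be the event that the walk started at $x$ satisfies
\[
S_j^\perp\in wB,\qquad |e_0\cdot(S_j-x)-|v|j|\le2\eps L\qquad(0\le j\le t),
\]
and that each of its first $t$ steps has longitudinal component smaller than $L/2$ in modulus. On $G_t$ the walk stays in $U$. We claim that, for large $V$,
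\begin{equation}\label{eq:pass}
\PP_x(G_t)\ge\tfrac12\exp\big(-(1+2\eps)\lp(V/L)L/|v|\big).
\end{equation}
For $d=1$ this follows from the law of large numbers.

Let $d\ge2$. By \eqref{eq:stable} and Skorokhod's invariance principle \cite[Theorem~16.14]{Ka}, the process $w^{-1}S^\perp_{\lfloor w^as\rfloor}$ converges to the L\'evy process $Y$ with generator $-\sigma(-\Delta)^{a/2}$. The kernel of $Y$ killed outside $B$ at time $M$, multiplied by $e^{\sigma\mu M}$, converges uniformly to $\varphi_1\otimes\varphi_1$ as $M\to\infty$. Here $\varphi_1$ is the ground state, which is positive and continuous in $B$. We may therefore fix $M$ such that, from every point of $\frac12\overline B$, the process stays in a compact subset of $B$ up to time $M$ and ends in $\frac12B$ with probability at least $2e^{-(1+\eps)\sigma\mu M}$.

This event is open in the Skorokhod topology, jointly with the starting point. Put $\tau=\lfloor Mw^a\rfloor$. For large $V$ and every starting point with $S_0^\perp\in\frac w2B$, the following then has probability at least $e^{-(1+\eps)\sigma\mu M}$:
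\[
S_j^\perp\in wB\quad\text{and}\quad|e_0\cdot(S_j-S_0)-|v|j|\le\eps|v|\tau\quad(j\le\tau),\qquad S_\tau^\perp\in\tfrac w2B.
\]
Here we also used that the longitudinal condition has probability tending to one. Since $\tau=o(L)$, the occurrence of this event in $\lceil t/\tau\rceil$ consecutive time blocks implies $G_t$. Moreover $\sigma\mu M/\tau\sim\lp(V/L)$ and $\lp(V/L)L\to\infty$. The Markov property gives \eqref{eq:pass}.

\smallskip
\noindent\emph{Step 2: the return jump.}
A \emph{cycle} is a path which starts in $D$, satisfies $G_t$ for some integer $t\in[(1-\eps)L/|v|,\,L/|v|]$, and then jumps into $D$. Its last step $z$ satisfies $e_0\cdot z\le-L/2$ and $|z|\le(1+4\eps)L$. Let $m$ be the minimum of $p$ over such steps, and let $\mathcal N\asymp L$ be the number of admissible times. Then
\[
\tfrac12\,\mathcal N\,(\#D)\,m\ge e^{-(1+5\eps)H(L)}
\]
for large $V$. Under (S) this follows from the regular variation of $h$. Under (P) the left-hand side is $L^{1+(1+r)-(d+\alpha)+o(1)}=L^{-c+o(1)}$.

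Put $\omega=e^{(1+7\eps)\Lambda}$, and give a path of length $t$ the weight $\omega^t$ times its probability. We have $H(L)+\lp(V/L)L/|v|=\Lambda L/|v|$. Hence the cycles starting at any given point of $D$ have total weight at least
\[
\exp\Big(\big[(1-\eps)(1+7\eps)-(1+5\eps)\big]\Lambda L/|v|\Big)\ge1.
\]
A concatenation of cycles determines its factors, because only their last steps satisfy $e_0\cdot z\le-L/2$. The paths in $U$ thus have infinite total weight. This implies $\omega e^{-\lambda(U)}\ge1$.
\end{proof}

\section{Coercivity after an exponential conjugation}\label{sec:conj}

Fix $\eta\in(0,1/4)$ and $\delta\in(0,1/2)$. Choose a unit vector $e$, parallel to a vector of $\Gamma^*$, such that $e\cdot v\ge(1-\eta)|v|$. Choose the basis of $\Gamma$ so that $b_2,\dots,b_d\in e^\perp$ and $\beta_0:=e\cdot b_1>0$. The height $s(x)=e\cdot x$ is then defined on $\widetilde\T$ modulo $N\beta_0$. Its level sets are copies of $e^\perp/N\Gamma'$, where $\Gamma'=\Gamma\cap e^\perp$.

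Let $\ell$ and $N$ be integers such that
\begin{equation}\label{eq:range}
\log V\le\ell\le(\log V)^3,\qquad N\ge V^2,\qquad \ell\text{ divides }N.
\end{equation}
Partition $\widetilde\T$ into the translates of $\ell\mathcal C$ by $\ell\Gamma$. We call them \emph{blocks}; each contains $\ell^d$ sites. Let $O\subset\T$ be any set, whose complement we regard as the set of traps. A block is \emph{good} if it contains fewer than $\delta\ell^d$ traps, and \emph{bad} otherwise. Let $\cG$ be the union of the good blocks. This is a simple form of the coarse graining of obstacles in \cite{Sz,An}. Let $T=\one_OP\one_O$, acting on $\ell^2(O)$.

\begin{proposition}\label{prop:key}
There are $V_0$ and $C$, depending only on $p,\eta,\delta$ and the chosen basis, with the following property. If $V\ge V_0$, \eqref{eq:range} holds and $|\cG|\le V$, then
\[
\sum_{t\ge0}e^{(1-3\eta)\Lambda t}\langle\one,T^t\one\rangle\le N^de^{CH(L)}.
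\]
\end{proposition}

In this section and the next, we work under these hypotheses. All error terms are uniform in $\ell$, $N$ and $O$ as $V\to\infty$. By Lemma~\ref{lem:scales}, we have $\ell^j\Lambda\to0$ for every $j$, $N^{-a}=o(\Lambda)$ and $L=o(N)$.

Let $A(s)$ be the $(d-1)$-dimensional measure of the section of $\cG$ at height $s$; for $d=1$ it is $0$ or $1$. The function $A$ is constant on each interval $[j\beta_0,(j+1)\beta_0)$, and its integral over a period is at most $V$. Put
\[
W(s)=\min\{\lp(A(s)),\Lambda\}.
\]
A function of $s$ is identified with its composition with $s(x)$.

\begin{lemma}\label{lem:slices}
For every real $f$ supported in $O$,
\[
\cE(f)\ge\sum_xW(x)f(x)^2-o(\Lambda)\|f\|^2.
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:slices}}]
If $x$ lies in a bad block $Q$, then $f$ vanishes at $\delta\ell^d$ or more sites of $Q$. Therefore
\[
f(x)^2\le\frac1{\delta\ell^d}\sum_{y\in Q\cap\T}(f(x)-f(y))^2.
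\]
Summing and using Lemma~\ref{lem:fourier}\textup{(i)}, we obtain
\begin{equation}\label{eq:poincare}
\sum_{x\notin\cG}f(x)^2\le C\ell^2\cE(f).
\end{equation}
For $d=1$ we have $W=\Lambda\one_{\cG^c}$, and the lemma follows.

Let $d\ge2$ and $0<\eps<1/4$, and take $F$ from Lemma~\ref{lem:fourier}\textup{(ii)}. On the section at height $s$, apply Lemma~\ref{lem:softFK} to $F$, with $E$ the section of $\cG$ and with area parameter $\max\{A(s),\lp^{-1}(\Lambda)\}$. The value of $\lp$ at this area is $W(s)\le\Lambda$. Integrate in $s$ and use $|\xi-(\xi\cdot e)e|\le|\xi|$. This gives
\[
(1+\eps)\sigma\|(-\Delta)^{a/4}F\|_{L^2}^2+K\Lambda\int_{\cG^c}F^2\ge\int WF^2-(\eps\Lambda+CN^{-a})\|f\|^2.
\]
By Lemma~\ref{lem:fourier}\textup{(ii)} and \eqref{eq:poincare}, the left-hand side is at most $\big(\frac{1+\eps}{1-\eps}+C_\eps\Lambda\ell^2\big)\cE(f)$. Since $W$ is constant on each cell $x+\mathcal C$,
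\[
\int WF^2\ge\sum_xWf^2-2\Lambda\|F-\tilde f\|_{L^2}\|f\|
\ge\sum_xWf^2-\Lambda^{1/2}\cE(f)-C_\eps\Lambda^{3/2}\|f\|^2.
\]
For large $V$, it follows that $(1+3\eps)\cE(f)\ge\sum Wf^2-2\eps\Lambda\|f\|^2$. Hence $\cE(f)\ge\sum Wf^2-5\eps\Lambda\|f\|^2$, and $\eps$ is arbitrary.
\end{proof}

The drift has to compensate for the wide sections, where $W$ is small. Put
\[
\phi(s)=\frac1{|v|}\big((1-\eta)\Lambda-\lp(A(s))\big)_+ .
\]
Let $\bar\phi$ be the mean of $\phi$ over a period, and let $\Psi$ be a periodic primitive of $\phi-\bar\phi$. By construction,
\begin{equation}\label{eq:compensate}
W+|v|\phi\ge(1-\eta)\Lambda,\qquad 0\le|v|\phi\le\Lambda.
\end{equation}

\begin{lemma}\label{lem:weight}
We have $\bar\phi=o(\Lambda)$ and $\osc\Psi\le(1-\eta)H(CL)$. For all $s,t\in\R$,
\begin{equation}\label{eq:increment}
|\Psi(s+t)-\Psi(s)|\le\min\{\Lambda|t|/|v|,\ (1-\eta)H(|t|)\}.
\end{equation}
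\end{lemma}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:weight}}]
Let $I$ be an interval no longer than a period. Let $J=I\cap\{\phi>0\}$, and suppose that $j=|J|>0$. The function $\lp$ is convex and nonincreasing, and $\int_JA\le V$. Jensen's inequality gives $\int_J\lp(A)\ge j\lp(V/j)$. Therefore
\begin{equation}\label{eq:j}
|v|\int_I\phi\le(1-\eta)j\big(\Lambda-\lp(V/j)\big)\le(1-\eta)|v|H(j).
\end{equation}
The last inequality is the definition \eqref{eq:Lambda} of $\Lambda$, tested with the length $j$.

On $J$ we have $\lp(A)<\Lambda$. By Lemma~\ref{lem:scales}, this forces $A\ge V/(CL)$ on $J$, and so $j\le CL$. Taking for $I$ a full period, we obtain $\bar\phi\le C\Lambda L/N=o(\Lambda)$ and $\osc\Psi\le\int_I\phi\le(1-\eta)H(CL)$.

The first bound in \eqref{eq:increment} follows from $|\Psi'|\le\Lambda/|v|$. For the second, we may assume that $t$ lies between $0$ and the period. The increment is the difference of the nonnegative numbers $\int_s^{s+t}\phi$ and $t\bar\phi$. The former is at most $(1-\eta)H(t)$ by \eqref{eq:j}. So is the latter, which is the mean of the former over $s$.
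\end{proof}

Call a step $z$ \emph{long} if $|z|>1/\Lambda$. Under (P), let $T_0$ be the operator obtained from $T$ by deleting the long steps. Under (S), let $T_0=T$. Put
\[
\omega=e^{(1-3\eta)\Lambda}.
\]

\begin{lemma}\label{lem:conj}
For large $V$ and every $U\subset O$,
\[
\sum_{t\ge0}\omega^t\langle\one_U,T_0^t\one_U\rangle\le\frac{2}{\eta\Lambda}\,e^{(1-\eta)H(CL)}\,\#U .
\]
\end{lemma}

\begin{proof}[\textbf{Proof of Lemma~\ref{lem:conj}}]
Let $M=e^{\Psi}T_0e^{-\Psi}$. We claim that, for real $f$ supported in $O$,
\begin{equation}\label{eq:coercive}
\langle f,(1-M)f\rangle\ge(1-2\eta-o(1))\Lambda\|f\|^2 .
\end{equation}
Since $M$ has nonnegative entries, we may assume $f\ge0$. Write $\Psi_z(x)=\Psi(x+z)-\Psi(x)$. Then
\begin{equation}\label{eq:split}
\langle f,(1-M)f\rangle\ge\cE(f)+\sum_zp(z)\sum_x\big(1-e^{-\Psi_z(x)}\big)f(x)f(x+z),
\end{equation}
where $z$ runs over the steps kept in $T_0$. Fix $R>0$ and put $m_R=\E[|X|;|X|>R]$. We split the sum over $z$ into three parts.

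\emph{Long steps.} These are present only under (S). By \eqref{eq:increment},
\[
p(z)e^{|\Psi_z(x)|}\le e^{-\eta h(|z|)/2}\le|z|^{-d-2}.
\]
Their contribution is therefore $O(\Lambda^2)\|f\|^2$.

\emph{Steps with $R<|z|\le1/\Lambda$.} Here $|1-e^{-\Psi_z}|\le C\Lambda|z|$. Their contribution is at most $Cm_R\Lambda\|f\|^2$ in modulus, with $C$ independent of $R$.

\emph{Steps with $|z|\le R$.} Here $1-e^{-\Psi_z}=\Psi_z+O_R(\Lambda^2)$. Let $\Psi'(x)$ denote the value of $\Psi'$ on $[s(x),s(x)+\beta_0)$. If $e\cdot z=k\beta_0$ with $k\ge0$, then $\Psi_z(x)=\beta_0\sum_{j=0}^{k-1}\Psi'(x+jb_1)$. If $k<0$, then $\Psi_z(x)=-\beta_0\sum_{j=k}^{-1}\Psi'(x+jb_1)$. For each $j$, Lemma~\ref{lem:fourier}\textup{(i)} gives
\[
\begin{aligned}
\sum_x\Psi'(x+jb_1)f(x)f(x+z)&=\sum_x\Psi'(x)f(x-jb_1)f(x-jb_1+z)\\
&=\sum_x\Psi'f^2+O_R\big(\Lambda\|f\|\cE(f)^{1/2}\big).
\end{aligned}
\]
No regularity of $\phi$ is needed here. Also, $\sum_{|z|\le R}p(z)\,e\cdot z=e\cdot v+O(m_R)$.

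We insert these estimates in \eqref{eq:split} and use $C_R\Lambda\|f\|\cE(f)^{1/2}\le\Lambda^{1/2}\cE(f)+C_R^2\Lambda^{3/2}\|f\|^2$. For fixed $R$ this gives
\[
\langle f,(1-M)f\rangle\ge(1-\Lambda^{1/2})\cE(f)+(e\cdot v)\sum_x(\phi-\bar\phi)f^2-(Cm_R+o(1))\Lambda\|f\|^2.
\]
By \eqref{eq:compensate} and the choice of $e$, we have $W+(e\cdot v)\phi\ge(1-2\eta)\Lambda$. Since $m_R\to0$ as $R\to\infty$, Lemmas~\ref{lem:slices} and~\ref{lem:weight} now yield \eqref{eq:coercive}.

For large $V$, it follows that $\langle f,(1-\omega M)f\rangle\ge\frac12\eta\Lambda\|f\|^2$. Testing this with a Perron eigenvector shows that $\omega M$ has spectral radius smaller than one. Hence $\sum_t\omega^tM^t=(1-\omega M)^{-1}$, and this operator has norm at most $2/(\eta\Lambda)$. Undoing the conjugation costs a factor of at most $e^{\osc\Psi}$.
\end{proof}

\section{Long jumps and the Faber--Krahn inequality}\label{sec:long}

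Under (P), the weight cannot absorb all the long jumps. To obtain the exponent $c$, we use that a long jump is useful only if it lands in or near $\cG$.

\begin{proof}[\textbf{Proof of Proposition~\ref{prop:key}}]
Under (S), we have $1/\Lambda\le e^{H(L)}$ for large $V$, and Lemma~\ref{lem:conj} with $U=O$ proves the assertion. We now assume (P).

Put $U=O\cap\cG$ and $U'=O\setminus\cG$, so that $\#U\le V$. A path in $O$ is given by a starting site and steps $z_1,\dots,z_t\in\Gamma$, and its weight is $\omega^tp(z_1)\cdots p(z_t)$. We have to bound the total weight of all such paths.

\smallskip
\noindent\emph{Step 1: excursions through the bad blocks.}
The block of a site $x\in U'$ contains at least $\delta\ell^d$ traps. By (P), all but a bounded number of the corresponding displacements $z$ satisfy $p(\pm z)\ge(C\ell)^{-d-\alpha-1/2}$. Hence the row and the column of $T$ indexed by $x$ both have sum at most $1-\kappa$, where
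\[
\kappa=\ell^{-\alpha-1}=L^{-o(1)}.
\]
For large $V$ we have $\omega(1-\kappa)\le1-\kappa/2$. Summing a geometric series, we find that each of the following families has total weight at most $4/\kappa$:
\begin{itemize}
\item[(a)] the paths with a given first site whose other sites all lie in $U'$;
\item[(b)] the paths with a given last site whose other sites all lie in $U'$.
\end{itemize}
Paths of length zero are included in both.

\smallskip
\noindent\emph{Step 2: a rank-one bound.}
For $x,y\in U$, let $K(x,y)$ be the total weight of the paths of positive length from $x$ to $y$ whose interior sites lie in $U'$. Let $K_0(x,y)$ be the contribution of those without a long step.

By (P) and $N\ge V^2$, the long steps joining two given sites of $\T$ have total probability at most $\Lambda^{d+\alpha+o(1)}$. A path counted in $K-K_0$ splits, at its first long step, into a path of type (a), that step, and a path of type (b). Since $\Lambda=L^{-1+o(1)}$,
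\[
K(x,y)\le K_0(x,y)+\beta\quad(x,y\in U),\qquad \beta=L^{-d-\alpha+o(1)}.
\]
By Lemmas~\ref{lem:conj} and~\ref{lem:scales},
\[
g:=\sum_{j\ge0}\langle\one,K_0^j\one\rangle=\sum_{t\ge0}\omega^t\langle\one_U,T_0^t\one_U\rangle\le L^{1+(1-\eta)c+(1+r)+o(1)}.
\]
The definition of $c$ now gives $\beta g\le L^{-\eta c+o(1)}\le1/2$. We expand the powers of $K_0+\beta\,\one\otimes\one$ according to the number of rank-one factors, and obtain
\[
\sum_{j\ge0}\langle\one,K^j\one\rangle\le g\sum_{i\ge0}(\beta g)^i\le2g.
\]

\smallskip
\noindent\emph{Step 3: conclusion.}
The paths which avoid $U$ have total weight at most $4N^d/\kappa$. We cut the other paths at their first and last visits to $U$. Their total weight is then at most $2g(4/\kappa)^2$. Both quantities are at most $N^dL^C$, and $H(L)\asymp\log L$. This proves the proposition.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:FK}}]
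Apply Proposition~\ref{prop:tube} with $V/(1+6\eps)$ in place of $V$, and use Lemma~\ref{lem:scales}\textup{(i)}. This gives a cylinder $U$ with $\#U\le V$ and $\lambda(U)\le(1+6\eps)(1+7\eps)\Lambda(V)$.

Conversely, let $\#U\le V$ and put $V'=V/(1-\delta)$. Choose $\ell$ and $N$ satisfying \eqref{eq:range} for $V'$, with $N$ so large that $U$ injects into $\T$. Let $O$ be the image of $U$. Every good block contains more than $(1-\delta)\ell^d$ sites of $O$, so $|\cG|\le V'$. The matrix $T$ dominates $(p(y-x))_{x,y\in U}$ entrywise. The convergence of the series in Proposition~\ref{prop:key} therefore gives
\[
\lambda(U)\ge(1-3\eta)\Lambda(V')\ge(1-3\eta)(1-\delta)\Lambda(V)
\]
for large $V$, uniformly in $U$. Since $\eps$, $\eta$ and $\delta$ are arbitrary, the theorem follows.
\end{proof}

\section{The annealed survival probability}\label{sec:ann}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:main}}]
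Fix $\eps\in(0,1/8)$. It is enough to bound the pinned expectation from below and $Z_n$ from above.

\smallskip
\noindent\emph{Step 1: the lower bound.}
Let $V$ be a minimizer for $F_n$. Since $\Lambda(V)\le F_n/n\to0$, we have $V\to\infty$. Let $U$ be the tube of Proposition~\ref{prop:tube}. Translate $U$ so that a nonnegative right Perron eigenvector of $(p(y-x))_{x,y\in U}$ attains its maximum at $0$. Then
\[
\PP(S_0,\dots,S_t\in U)\ge e^{-\lambda(U)t}\qquad(t\ge0).
\]
Choose $z\in\Gamma$ with $10L\le|z|\le11L$. From any site of $U$, the walk moves to $z$ and then to $0$ with probability at least $e^{-CH(L)}$. Consequently
\[
\E[e^{-\nu R_n};S_n=0]\ge\exp\big(-\nu(\#U+1)-n\lambda(U)-CH(L)\big).
\]
Since $H(L)\le H(V)=o(V)$ and $\nu V\le F_n$, the right-hand side is at least $\exp(-(1+7\eps+o(1))F_n)$.

\smallskip
\noindent\emph{Step 2: the cost of the good blocks.}
Take $\eta=\eps$, $\ell=\lceil\log n\rceil^2$ and $N=\ell n^2$. As in \cite{DV75,DV79}, we project the walk onto $\T$, which can only decrease its range. Let $\mathbf P$ be the law under which each site of $\T$ belongs to $O$ independently with probability $e^{-\nu}$. Then
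\[
Z_n\le\mathbf E\big[\min\{1,\langle\one,T^n\one\rangle\}\big].
\]
A given block is good with probability at most $e^{-\nu(1-\delta)\ell^d}\sum_{i\le\delta\ell^d}\binom{\ell^d}{i}$. Fix $\delta$ so small that this is at most $e^{-(1-\eps)\nu\ell^d}$. There are at most $N^{dk}$ ways to choose $k$ blocks, and $\log N=o(\ell^d)$. Hence, for large $n$,
\begin{equation}\label{eq:goodvolume}
\mathbf P(|\cG|\ge V)\le e^{-(1-2\eps)\nu V}\qquad\text{for all }V\ge0.
\end{equation}

\smallskip
\noindent\emph{Step 3: the upper bound.}
Put $V_j=j\eps F_n/\nu$ for $0\le j\le J=\lceil1/\eps\rceil$. Since $F_n=n^{1-1/q+o(1)}$, condition \eqref{eq:range} holds for each $V_j$ with $j\ge1$ when $n$ is large. On the event $V_{j-1}\le|\cG|<V_j$, Proposition~\ref{prop:key} gives
\[
\langle\one,T^n\one\rangle\le N^de^{CH(V_j)}e^{-(1-3\eps)n\Lambda(V_j)}=e^{-(1-3\eps)n\Lambda(V_j)+o(F_n)}.
\]
By the definition of $F_n$, we have $\nu V_{j-1}+n\Lambda(V_j)\ge(1-\eps)F_n$. Also $\nu V_J\ge F_n$. Together with \eqref{eq:goodvolume}, this yields
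\[
Z_n\le e^{-(1-2\eps)F_n}+J\,e^{-(1-3\eps)(1-\eps)F_n+o(F_n)}.
\]
We let $n\to\infty$ and then $\eps\to0$ in Steps~1 and~3, and the theorem follows.
\end{proof}

\end{document}
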